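# Harnack inequalities for the stochastic heat equation with measurable multiplicative noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Wang's dimension-free Harnack inequality, for every power $p>1$, for the stochastic heat equation with multiplicative space-time white noise on the line or the circle. The constant depends only on $p$ and on upper and lower bounds for the noise coefficient. For a coefficient that is merely Borel measurable, we construct a Markov solution that satisfies the inequality. For a continuous function of the solution alone, we prove uniqueness in law. The method also removes the lower bound on $p$ from Wang's theorem for SDEs.

## 1. Introduction

Wang [W] proved dimension-free Harnack inequalities for SDEs with multiplicative noise. His stated motivation was that, for SPDEs, such inequalities were known only for additive noise. The basic SPDE with multiplicative noise is

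$$\partial_tu=\tfrac12\partial_x^2u+\sigma(t,x,u)\dot W,\qquad 0<\lambda\le\sigma\le\Lambda. \tag{1}$$

Here $W$ is space-time white noise and $x\in\mathbb X$, where $\mathbb X=\mathbb R$ or $\mathbb X=\mathbb T=\mathbb R/\mathbb Z$.

In finite dimensions, uniform ellipticity gives three classical theorems: weak existence for measurable coefficients [K], a Harnack inequality for measurable coefficients [KS], and uniqueness in law for continuous coefficients [SV]. Their proofs depend on the dimension. We prove a counterpart of each for (1).

### Previously known results

* **Harnack inequalities.** Wang's inequality requires $p>(1+\delta/\lambda)^2$, where $\delta$ measures the oscillation of the diffusion matrix. Its extensions to SPDEs, such as [Z], treat Hilbert–Schmidt perturbations of a fixed noise operator, which excludes (1). For white noise with Lipschitz $\sigma$, the strong Feller property [PZ] and the weaker log-Harnack inequality [WZ] are known, with constants depending on the Lipschitz constant. Xie [X] remarks that the inequality with a power seems unavailable in this setting.
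* **Existence.** Weak solutions are known to exist when $\sigma$ is continuous in $u$ [S].
* **Uniqueness.** Pathwise uniqueness holds for Hölder exponents $\ge3/4$ [MP, LXY1]. For nondegenerate $\sigma(u)$, Han proved uniqueness in law for exponents $>3/4$ [H1] and, on $\mathbb T$, for exponents $>2/3$ [H2] and finally for every positive exponent [H3]. Without nondegeneracy it can fail below $3/4$ [MMP].

### New results

Let $G_t$ denote the heat kernel and the heat semigroup on $\mathbb X$. Let $\mathcal E=C(\mathbb T)$ on the circle. On the line, let $\mathcal E$ be the space of continuous $\phi$ with $\sup_x e^{-\varepsilon|x|}|\phi(x)|<\infty$ for all $\varepsilon>0$, with the topology of these norms. A *weak solution* from $\phi\in\mathcal E$ is an adapted continuous $\mathcal E$-valued process, on some filtered space carrying a white noise, such that

$$u(t,x)=G_t\phi(x)+\int_0^t\!\!\int G_{t-s}(x-y)\,\sigma(s,y,u(s,y))\,W(ds,dy).$$

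Put $t_*=t$ on $\mathbb R$ and $t_*=t\wedge1$ on $\mathbb T$.

**Theorem 1.** *Let $\sigma:[0,\infty)\times\mathbb X\times\mathbb R\to[\lambda,\Lambda]$ be Borel. There is a Markov family of weak solutions of (1), one for each starting time and initial state, whose transition operators have the following property. For every $p>1$ there is $C=C(p,\lambda,\Lambda)$ such that*

$$\big(P_{s,s+t}f(\phi)\big)^p\le P_{s,s+t}f^p(\psi)\,\exp\Big\{C\Big(\frac{\|\phi-\psi\|_{1}}{t_*^{3/4}}+\frac{\|\phi-\psi\|_{2}^2}{t_*}\Big)\Big\} \tag{2}$$

*for all $s\ge0$, $t>0$, bounded Borel $f\ge0$, and $\phi,\psi\in\mathcal E$ with $\phi-\psi\in L^1\cap L^2$.*

*If $\sigma$ is $L$-Lipschitz in its last variable, the exponent can be replaced by $C(p,\lambda,\Lambda,L)\|\phi-\psi\|_2^2/(t\wedge1)$.*

By duality, the two transition laws in (2) are equivalent, and their relative density has moments of all orders. The case $p=2$ bounds their total variation distance by a constant times the square root of the exponent. In particular, on $\mathbb T$ the process is strong Feller, with a modulus depending only on $\lambda,\Lambda,t$.

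**Theorem 2.** *Let $\sigma=\sigma(u)$ take values in $[\lambda,\Lambda]$ and be continuous or monotone. Then (1) has a unique weak solution in law from every $\phi\in\mathcal E$, on $\mathbb R$ and on $\mathbb T$. Its semigroup therefore satisfies (2).*

**Theorem 3.** *Let $dX=b(t,X)dt+\sigma(t,X)dB$ be a nonexplosive SDE in $\mathbb R^d$. Assume the coefficients are Borel, locally bounded, and locally Lipschitz in $x$ locally uniformly in $t$. Assume also that*

$$\|\sigma(t,x)-\sigma(t,y)\|_{HS}^2+2\langle b(t,x)-b(t,y),x-y\rangle\le K_0|x-y|^2,$$
$$\sigma^*\sigma\ge\lambda^2I,\qquad |(\sigma(t,x)-\sigma(t,y))^*(x-y)|\le\delta|x-y|,$$

*with $K_0\geq0$. Then for every $p>1$,*
$$(P_tf(x))^p\le P_tf^p(y)\exp\{C|x-y|^2/(t\wedge1)\},$$
*where $C=C(p,K_0,\lambda,\delta)$ does not depend on $d$.*

These are Wang's conditions (A1)–(A4). The last inequality is written with the adjoint, which is the form that enters Itô's formula.

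To my knowledge, the power inequality for (1) is new even for smooth $\sigma$, and weak existence is new for Borel $\sigma$. I do not prove uniqueness for general Borel $\sigma$, and I do not know whether the $L^1$ term in (2) is necessary.

### Method and credit

We use Wang's coupling by a linear drift. We estimate it through the variational formula for entropy of Föllmer and Boué–Dupuis (see [BD, L]). Theorem 1 then rests on three new steps.

1. Choosing the time scale of the coupling by pigeonhole gives every $p>1$ (Lemma 5).
2. The difference of two ordered solutions is nonnegative, so its mass controls its quadratic variation. This replaces all regularity of $\sigma$ (Lemma 6).
3. A square function estimate gives a Krylov-type bound (Lemma 7). The use of square functions for absolute continuity is in the spirit of [FKP].

Theorem 2 uses the convex comparison of Cox, Fleischmann and Greven [CFG]; see also [JKM]. Li, Xiong and Yang [LXY2] already combine lattice upper and lower bounds, rescaling and short-time estimates, for nonnegative solutions with coefficient $\sqrt{uG(x,u)}$. The paper [LS] also points to work of Mytnik and Weinberger on nonnegative solutions, which I have not seen. I claim no priority for that strategy.

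## 2. Comparison for Lipschitz equations

Let $Z$ be the stochastic convolution of a predictable field bounded by $M$. The standard estimate [Wa, S] is

$$\|Z(t,x)-Z(t',x')\|_{L^q(\Omega)}\le C_{q,T}M\big(|t-t'|^{1/4}+|x-x'|^{1/2}\big),\qquad t,t'\le T. \tag{3}$$

It implies that solutions with a common initial state and a common bound $M$ are tight in $C([0,\infty),\mathcal E)$.

Call a random coefficient $g(t,x,r)$ *regular* if it is predictable, bounded, and uniformly Lipschitz in $r$. The equation with a regular coefficient has a pathwise unique solution.

Let $\mathcal C$ be the class of smooth functions $F$ of finitely many real variables whose derivatives of each order $\ge2$ are bounded and which satisfy $\partial_i\partial_jF\ge0$ for all $i,j$, including $i=j$. For random fields, write $U\preceq V$ if
$$\mathbb EF(U(x_1),\dots,U(x_k))\le\mathbb EF(V(x_1),\dots,V(x_k))$$
for all points $x_i$ and all $F\in\mathcal C$. We identify functions on $\mathbb T$ with periodic functions on $\mathbb R$.

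**Lemma 4.** *Let $u,u'$ solve equations with regular coefficients $g,g'$ bounded by $M$ and with deterministic initial states.*

*(a) If the coefficients and noises coincide, then $\mathbb E(u-u')^+(t,x)\le G_t(u_0-u_0')^+(x)$.*

*(b) Let $u_0=u_0'$. Suppose that on $[-R,R]$ the noises coincide and $g=g'$ up to a stopping time $\zeta$. One solution may live on $\mathbb T$ and the other on $\mathbb R$ if $R<1/2$. Then for $|x|<R$ and $t\le T$,*
$$\mathbb E\big[|u-u'|(t,x);\,t\le\zeta\big]\le C_TMe^{-(R-|x|)^2/(2t)}.$$

*(c) Let $u_0=u_0'$ and $g'=\varsigma(r)$, with $0\le\varsigma\in C_b^\infty$. If $|g(t,x,r)|\le\varsigma(r)$ everywhere, then $u_t\preceq u'_t$. If $|g(t,x,r)|\ge\varsigma(r)$ everywhere, then $u'_t\preceq u_t$.*

*Proof.* Use the cells $J_i=[i/n,(i+1)/n)$ of $\mathbb T$. When $\mathbb X=\mathbb R$, use the cells of $[-n,n)$ with periodic boundary conditions. Put $(Az)_i=\frac{n^2}2(z_{i+1}-2z_i+z_{i-1})$ and solve

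$$dU_i=(AU)_i\,dt+n\int_{J_i}g(t,y,U_i)\,W(dt,dy),\qquad U_i(0)=u_0(i/n).$$

Let $u_n=U_i$ on $J_i$, and let $u_n=u$ off the cells.

The mild form of this system has kernel $G^n_t(x,y)=n(e^{tA})_{ij}\le C_Tt^{-1/2}$ for $x\in J_i$, $y\in J_j$. By the local central limit theorem and Scheffé's lemma, $G^n_t(x,\cdot)\to G_t(x-\cdot)$ in $L^1$. The uniform bound then gives convergence in $L^2([0,T]\times\mathbb X)$. The deterministic parts converge pointwise, because the random walks have uniformly bounded exponential moments.

Split the stochastic integrand of $u_n-u$ as $(G^n-G)g(u_n)+G\,(g(u_n)-g(u))$. By Fatou's lemma, the finite quantity
$$\epsilon(t)=\sup_{s\le t,\,x}\limsup_n\mathbb E|u_n-u|^2(s,x)$$
satisfies $\epsilon(t)\le C\int_0^t(t-s)^{-1/2}\epsilon(s)\,ds$. Hence $\epsilon=0$, and it suffices to argue on the lattice.

(a) Put $w=U-U'$. The martingale part of $w_i$ has quadratic variation at most $C_nw_i^2\,dt$, so $w_i$ has no local time at zero. Tanaka's formula gives $dw_i^+\le(Aw^+)_i\,dt+d(\text{martingale})$. Thus $\mathbb Ew^+(t)\le e^{tA}w^+(0)$.

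(b) The same inequality holds for $|w_i|$, up to time $\zeta$, on cells contained in $[-R,R]$. On these cells $\mathbb E[|w_i(t)|;t\le\zeta]$ is therefore a subsolution of the discrete heat equation with zero initial values. It is at most $C_TM$ on every cell, because the deterministic parts cancel. So it is at most $C_TM$ times the probability that the random walk leaves these cells by time $t$. The limit of this probability is at most $2e^{-(R-|x|)^2/(2t)}$.

(c) Let $\Phi(t,z)=\mathbb E_zF(U'(t))$ with $F\in\mathcal C$, and put $a=n\varsigma^2/2$. By differentiability of the stochastic flow, $\Phi$ is smooth and $H_{ij}=\partial_i\partial_j\Phi$ grows at most linearly in $z$. Also
$$\partial_t\Phi=\mathcal L\Phi:=\langle Az,\nabla\Phi\rangle+\sum_ia(z_i)\partial_i^2\Phi.$$
Differentiating twice gives

$$\partial_tH_{ij}=\big(\mathcal L+a'(z_i)\partial_i+a'(z_j)\partial_j+1_{i=j}a''(z_i)\big)H_{ij}+\sum_k(A_{ki}H_{kj}+A_{kj}H_{ik}).$$

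All entries other than $H_{ij}$ have nonnegative coefficients. For large $C$ and any $\varepsilon>0$, the functions $H_{ij}+\varepsilon e^{Ct}(1+|z|^2)$ form a strict supersolution. They are positive initially and for large $|z|$, so they cannot have a first zero. Hence $H_{ij}\ge0$.

By Itô's formula, $\Phi(T-t,U(t))$ has drift
$$\frac{n^2}2\sum_iH_{ii}\int_{J_i}\big(g(t,y,U_i)^2-\varsigma(U_i)^2\big)dy.$$
This has the required sign in both cases. ∎

## 3. The Harnack inequality for Lipschitz coefficients

In §§3.1–3.3, $\sigma$ is $L$-Lipschitz in its last variable. We prove (2) with a constant independent of $L$. We take the starting time to be $0$ and write $P_T=P_{0,T}$.

It suffices to treat ordered $\phi,\psi$. The general case follows by passing through $\phi\wedge\psi$ and using the power $\sqrt p$ twice. By density, we may also assume that $\log f$ is a bounded Lipschitz function of finitely many point values.

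### 3.1. Reduction to a second moment

Let $u$ start from $\phi$, and work in the filtration of $W$. Define
$$\frac{dQ}{d\mathbb P}=\frac{f(u_T)}{P_Tf(\phi)}.$$
This density is bounded above and away from zero. By martingale representation and Girsanov's theorem, there is a predictable $\alpha$ such that $\widetilde W=W-\alpha\,dt\,dx$ is a $Q$-white noise and

$$\log P_Tf(\phi)=\mathbb E_Q\log f(u_T)-\tfrac12\mathsf e([0,T]),\qquad \mathsf e(I):=\mathbb E_Q\int_I\|\alpha_t\|_2^2\,dt. \tag{4}$$

For a deterministic bounded step function $k\ge0$, let $v$ solve
$$\partial_tv=\tfrac12\partial_x^2v+\sigma(t,x,v)\dot W+k(t)(u-v),\qquad v_0=\psi.$$
The measure $\mathsf e$ does not depend on $k$, so we may choose $k$ in terms of $\mathsf e$.

Put $\Gamma(t)=\int_0^tk$. The field $e^\Gamma(u-v)$ solves the equation with the regular coefficient
$$e^{\Gamma}\big[\sigma(t,x,u)-\sigma(t,x,u-e^{-\Gamma}r)\big],$$
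which vanishes at $r=0$. By Lemma 4(a), $u-v$ keeps its initial sign. Thus $w=|u-v|$ satisfies

$$\partial_tw=\tfrac12\partial_x^2w-kw+\theta\,(\dot{\widetilde W}+\alpha),\qquad w\ge0,\qquad|\theta|\le\min(\Lambda,Lw), \tag{5}$$

and

$$\mathbb E_{\mathbb P}\,w(t,x)=e^{-\Gamma(t)}G_t|\phi-\psi|(x). \tag{6}$$

The field $v$ solves (1) driven by $\dot{\widetilde W}+\alpha+\beta$, where $\beta=k(u-v)/\sigma(t,x,v)$. Therefore

$$p\,\mathbb E_Q\log f(v_T)\le\log P_Tf^p(\psi)+\tfrac12\mathbb E_Q\int_0^T\|\alpha+\beta\|_2^2\,dt. \tag{7}$$

To see this, switch off the shift $\alpha+\beta$ when its energy reaches $j$. Let $v^j$ be the resulting solution, and let $R_j$ be the Girsanov density that removes the shift. Then $P_Tf^p(\psi)=\mathbb E_Q[R_jf^p(v^j_T)]$. Apply Jensen's inequality to the logarithm and let $j\to\infty$.

Put $m_1(t)=\mathbb E_Q\|w_t\|_1$ and $m_2(t)=\mathbb E_Q\|w_t\|_2^2$. Combine (4) and (7) with
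$$\|\alpha+\beta\|_2^2\le\tfrac{p+1}2\|\alpha\|_2^2+\tfrac{p+1}{p-1}\|\beta\|_2^2.$$
This gives

$$\log\frac{(P_Tf(\phi))^p}{P_Tf^p(\psi)}\le-\frac{p-1}4\,\mathsf e([0,T])+\frac{p+1}{2(p-1)\lambda^2}\int_0^Tk^2m_2\,dt+p\,\mathbb E_Q\log\frac{f(u_T)}{f(v_T)}. \tag{8}$$

By (6) and the boundedness of $dQ/d\mathbb P$, the last term tends to zero as $\Gamma(T)\to\infty$. We therefore need a rate $k$ whose cost $\int k^2m_2$ uses only a small fraction of $\mathsf e([0,T])$.

### 3.2. Choosing the rate

Put
$$D_\tau(t)=\tau^{-3/4}m_1(t)+\tau^{-1}m_2(t).$$

**Lemma 5.** *Suppose there are $K,C_0\ge1$ such that the following hold for every $k$ and every interval $I=[t,t+\tau]\subset[0,S]$.*

*(i) If $k\equiv0$ or $k\equiv K/\tau$ on $I$, then $\sup_ID_\tau\le C_0(D_\tau(t)+\mathsf e(I))$.*

*(ii) If $k\equiv K/\tau$ on $I$, then $D_\tau(t+\tau)\le\frac14D_\tau(t)+C_0\mathsf e(I)$.*

*Then for every $\varepsilon>0$ there are step functions $k$ supported in $[0,S]$, with $\int k$ arbitrarily large, such that*
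$$\int k^2m_2\,dt\le\varepsilon\,\mathsf e([0,S])+C(\varepsilon,K,C_0)\,D_S(0).$$

*Proof.* Write $e=\mathsf e([0,S])$. Fix $\rho\in(0,1)$ and an integer $N$, and put $a_j=S(\rho/3)^j$. For some $1\le j\le N$ we have $\mathsf e([a_j,a_{j-1}])\le e/N$. Put $a=a_j$ and $\tau=a/\rho$. Then $a+2\tau\le a_{j-1}$.

Let $\tau_i=2^{-i}\tau$, $t_0=a$ and $t_{i+1}=t_i+\tau_i$. Set $k=K/\tau_i$ on $[t_i,t_{i+1})$ for $0\le i<J$, and $k=0$ elsewhere. Then $\int k=KJ$, and $J$ is arbitrary.

Write $d_i=D_{\tau_i}(t_i)$ and $e_i=\mathsf e([t_i,t_{i+1}])$. Since $D_{\tau_i/2}\le2D_{\tau_i}$, condition (ii) gives $d_{i+1}\le\frac12d_i+2C_0e_i$. Hence $\sum_{i<J}d_i\le2d_0+4C_0e/N$. By (i),
$$\int k^2m_2\,dt\le K^2C_0\sum_{i<J}(d_i+e_i)\le C_1(d_0+e/N),$$
where $C_1$ depends only on $K$ and $C_0$.

Finally, (i) on $[0,a]$ gives
$$d_0\le\rho^{3/4}D_a(a)\le\rho^{3/4}C_0\big((3/\rho)^ND_S(0)+e\big).$$
Choose $\rho$ and $N$ so that $C_1(C_0\rho^{3/4}+1/N)\le\varepsilon$. ∎

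### 3.3. An estimate that uses no regularity

**Lemma 6.** *Conditions (i) and (ii) hold for $S=T_*$, with $K$ and $C_0$ depending only on $\Lambda$.*

*Proof.* Translate $I$ so that it starts at zero, and rescale:
$$w\mapsto\tau^{-1/4}w(\tau t,\sqrt\tau x),\qquad\theta\mapsto\theta(\tau t,\sqrt\tau x),\qquad\alpha\mapsto\tau^{3/4}\alpha(\tau t,\sqrt\tau x).$$
This preserves the form of (5), the bound $|\theta|\le\Lambda$, and $e:=\mathsf e(I)$. It turns $D_\tau$ into $D_1$.

So we may assume $I=[0,1]$ and $k\equiv K\ge0$, on the line or on a circle of length at least one. In either case $G_r(0)\asymp r^{-1/2}$ for $r\le4$, with absolute constants. Below, expectations are under $Q$, and constants depend only on $\Lambda$.

*Step 1: mass controls quadratic variation.* Put $\Theta=\mathbb E\int_0^1\|\theta_t\|_2^2\,dt$. It is finite by (6), since $\theta^2\le\Lambda Lw$. Taking expectations in the mild form of (5) and integrating in $x$ gives

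$$m_1(t)\le e^{-Kt}m_1(0)+\sqrt{\Theta e}. \tag{9}$$

For fixed $x$, the process $N_t(x)=G_{2-t}w_t(x)$ is a nonnegative semimartingale. Its drift is $-KN_t+G_{2-t}(\theta_t\alpha_t)$. Its quadratic variation has rate
$$q_t(x)=\int G_{2-t}(x-y)^2\theta_t(y)^2\,dy\le C.$$
Apply Itô's formula to the nonnegative process $1-e^{-N_t}$. This gives
$$\tfrac12\mathbb E\int_0^1e^{-N_t}q_t\,dt\le\mathbb EN_0+\mathbb E\int_0^1G_{2-t}|\theta_t\alpha_t|\,dt.$$
Moreover $q_t\le e^{-N_t}q_t+CN_t$ and $\int q_t\,dx\ge c\|\theta_t\|_2^2$. Integrating in $x$ and using (9), we get $\Theta\le C(m_1(0)+\sqrt{\Theta e})$. Therefore

$$\Theta\le C(m_1(0)+e),\qquad\sup_{t\le1}m_1(t)\le C(m_1(0)+e). \tag{10}$$

*Step 2: shorter intervals.* The constants in (10) do not depend on $K$. We may therefore rescale and apply (10) on $[t-r,t]\subset[0,1]$:

$$\mathbb E\int_{t-r}^t\|\theta_s\|_2^2\,ds\le C\big(r^{3/4}m_1(t-r)+r^{3/2}e\big)\le Cr^{3/4}(m_1(0)+e). \tag{11}$$

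*Step 3: the $L^2$ norm.* The mild form and the Itô isometry give

$$m_2(t)\le3e^{-2Kt}m_2(0)+3\Lambda^2e+C\int_0^te^{-2K(t-s)}(t-s)^{-1/2}\,\mathbb E\|\theta_s\|_2^2\,ds. \tag{12}$$

Split the integral according to $2^{-j-1}<t-s\le2^{-j}$. By (11), it is at most $C\epsilon_K(m_1(0)+e)$, where
$$\epsilon_K=\sum_{j\ge0}2^{-j/4}\exp(-K2^{-j}).$$
Since $\epsilon_K$ is bounded, this and (10) prove (i).

By (9) and (10), $m_1(1)\le(e^{-K}+\frac18)m_1(0)+Ce$. Since $\epsilon_K\to0$ as $K\to\infty$, adding (12) proves (ii) for a sufficiently large $K$. ∎

Now use Lemma 5 in (8), with $\varepsilon=\lambda^2(p-1)^2/(2(p+1))$, and let $\int k\to\infty$. The terms containing $\mathsf e$ have a nonpositive sum. This proves (2) for Lipschitz $\sigma$, with $C=C(p,\lambda,\Lambda)$.

For the last assertion of Theorem 1, take $S=T\wedge1$ and omit $m_1$ from $D_\tau$. The proof of Lemma 5 is unchanged. Since $\tau\le1$, we still have $|\theta|\le Lw$ after rescaling. Then (12) and the singular Gronwall lemma give $\sup_{t\le1}m_2(t)\le C_L(m_2(0)+e)$. Inserting this in (12) gives
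$$m_2(1)\le(3e^{-2K}+C_LK^{-1/2})\,m_2(0)+C_Le\qquad(K\ge1).$$
Thus (i) and (ii) hold, and (8) gives the assertion.

### 3.4. Proof of Theorem 3

Take $\log f$ bounded and Lipschitz, and define $Q$ and $\alpha$ as in §3.1. Let $Y$ start from $y$, with the same Brownian motion and the additional drift $k(t)(X-Y)$. For $w=X-Y$,
$$d|w|^2\le(K_0-2k)|w|^2dt+2\big\langle(\sigma(t,X)-\sigma(t,Y))^*w,\,dB\big\rangle.$$
So $Y$ does not explode, and $\mathbb E_{\mathbb P}|w_t|^2\le e^{K_0t-2\Gamma(t)}|x-y|^2$. Hence (8) holds with $m_2=\mathbb E_Q|w|^2$, and its last term vanishes as $\Gamma(T)\to\infty$.

Under $Q$, the additional drift of $|w|^2$ is at most $2\delta|w||\alpha|\le\tau^{-1}|w|^2+\tau\delta^2|\alpha|^2$. If $k$ is constant on $I=[t,t+\tau]$ and $\tau\le1$, Gronwall's lemma gives
$$m_2(s)\le e^{K_0+1}\big(e^{-2k(s-t)}m_2(t)+\tau\delta^2\mathsf e(I)\big),\qquad s\in I.$$
This gives (i) and (ii) with $m_1$ omitted and $S=T\wedge1$. Lemma 5 and (8) finish the proof. ∎

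## 4. Measurable coefficients

**Lemma 7 (Krylov-type estimate).** *Let $u$ be the sum of $G_t\phi$ and the stochastic convolution of any predictable field $g$ with $\lambda\le|g|\le\Lambda$. If $B\subset[0,T]\times[-N,N]\times\mathbb R$ is a Borel set of Lebesgue measure at most $\eta$, then*
$$\mathbb E\int_0^T\!\!\int_{-N}^N1_B(t,x,u(t,x))\,dx\,dt\le\frac{C(T,N,\lambda,\Lambda)}{\log(1+1/\eta)}.$$

*Proof.* Fix $(t,x)$ with $0<t\le T$. The process $X_s=G_{t-s}u_s(x)$ is a continuous martingale ending at $u(t,x)$. Parametrize it by the decreasing variable $\rho=\sqrt{(t-s)/\pi}$, and put $\kappa=\lambda^2/2$.

On the line, $G_r^2=(4\pi r)^{-1/2}G_{r/2}$. Hence
$$d\langle X\rangle=(\kappa+a(\rho)+\beta(\rho))\,|d\rho|,\qquad a(\rho):=G_{\pi\rho^2/2}\big[g^2(t-\pi\rho^2,\cdot)\big](x)-\kappa\in[\kappa,\Lambda^2],$$
with $\beta=0$. On the circle the same formula holds with $0\le\beta\le C\rho$. There $\beta$ comes from the cross terms in the square of the periodized kernel, whose total mass is at most one.

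*Step 1: predicting the remaining variance.* Choose a smooth function $\chi$ on $[1,2]$, equal to $-1$ near $1$ and to $0$ near $2$, with
$$\int\chi=1,\qquad\int\chi^-\le\frac{\kappa}{2\Lambda^2}.$$
Integration by parts gives $\int_1^2r\chi'(r)\,dr=0$. For $\rho\le\rho_0:=\frac12\sqrt{t/\pi}$, put
$$R(\rho)=\int_\rho^{2\rho}\chi(r/\rho)a(r)\,dr,\qquad\delta(\rho)=\int_1^2r\chi'(r)a(\rho r)\,dr.$$
Both are adapted, because larger values of $\rho$ correspond to earlier times. Moreover $\kappa\rho/2\le R\le C\rho$, and $R'=a-\delta$ almost everywhere.

*Step 2: an entropy bound.* Let $\gamma_r$ denote Gaussian convolution on $\mathbb R$ with variance $r$. Take $f=1+\varphi/\eta$ with $0\le\varphi\in C_c^\infty(\mathbb R)$, and put $\ell_\rho=\log\gamma_{\kappa\rho}f$. Then $\partial_\rho\ell=\frac\kappa2(\ell''+\ell'^2)$.

By Itô's formula, the drift of $(\gamma_{R}\ell_\rho)(X)$ per unit $|d\rho|$ is
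$$\tfrac12(\kappa+a+\beta)\gamma_R\ell''-\tfrac12(a-\delta)\gamma_R\ell''-\tfrac\kappa2\gamma_R(\ell''+\ell'^2)=\tfrac12(\beta+\delta)\gamma_R\ell''-\tfrac\kappa2\gamma_R(\ell'^2).$$
Gaussian integration by parts gives $|\gamma_R\ell''|\le R^{-1/2}(\gamma_R(\ell'^2))^{1/2}$. So the drift is at most $(\beta+\delta)^2/(8\kappa R)$. Also
$$\sup\ell_{\rho_0}\le\log(1+Ct^{-1/4})+\|\varphi\|_1/\eta.$$
Integrating from $\rho_0$ down to $0$ yields

$$\mathbb E\log f(u(t,x))\le\log(1+Ct^{-1/4})+\frac{\|\varphi\|_1}\eta+C+C\,\mathbb E\,\mathcal S(t,x), \tag{13}$$

where $\mathcal S(t,x)=\int_0^{\rho_0}\delta(\rho)^2\,d\rho/\rho$. By monotone convergence, (13) holds when $\varphi$ is the indicator of an open set. By outer regularity, it holds for indicators of Borel sets.

*Step 3: the square function.* We claim that $\int_0^T\int_{-N}^N\mathcal S\,dx\,dt\le C$ for every realization of $g$.

Regard $g$ as a function on the line. Replacing $g^2$ by $g^21_{[0,T]\times[-N-1,N+1]}$ changes $\delta(\rho)$ by $O(\rho)$ when $|x|\le N$. After this replacement, $\delta(\rho)$, as a function of $(t,x)$, is obtained from a function of bounded $L^2(\mathbb R^2)$ norm by the Fourier multiplier
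$$\mu\big(\rho^2(i\omega+\xi^2/2)\big),\qquad\mu(z)=\int_1^2r\chi'(r)e^{-\pi r^2z}\,dr.$$
For $\operatorname{Re}z\ge0$, the identity $\mu(0)=0$ and an integration by parts give $|\mu(z)|\le C\min(|z|,|z|^{-1})$. Thus $\int_0^\infty|\mu(\rho^2z)|^2\,d\rho/\rho\le C$ uniformly in $z$. Plancherel's theorem proves the claim.

Apply (13) to the section of $B$ over $(t,x)$, and integrate in $(t,x)$. ∎

**Proof of Theorem 1.** Mollify $\sigma$ in its last variable. This gives regular coefficients $\sigma_n$ with values in $[\lambda,\Lambda]$ that converge to $\sigma$ locally in measure. Let $P^n_{s,t}$ be their transition operators.

*The limit.* Put $d(\phi,\psi)=\int|\phi-\psi|e^{-|x|}dx$. By Lemma 4(a), on bounded time intervals the operators $P^n_{s,t}$ increase $d$-Lipschitz constants by a factor bounded uniformly in $n$. Together with (3), this makes the functions $P^n_{s,t}f(\phi)$ equicontinuous in $(s,t,\phi)$, for each bounded $d$-Lipschitz $f$.

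By tightness and a diagonal argument, the kernels converge weakly along one subsequence for all $(s,t,\phi)$. Call the limits $P_{s,t}$. For $f$ as above, $P^n_{s,t}f\to P_{s,t}f$ uniformly on compact sets. Hence the finite-dimensional distributions converge to those of a Markov process with kernels $P_{s,t}$. By tightness, the path laws converge too.

Inequality (2) passes to the limit for bounded continuous $f$. It extends to bounded Borel $f$ by density.

*The equation.* Fix the starting time and initial state. By Skorokhod's theorem, we may assume $u^n\to u$ almost surely. The estimate of Lemma 7 passes to $u$, by Fatou's lemma for open $B$ and then by outer regularity.

Fix a bounded box in the variables $(t,x,r)$, and fix $\eta>0$. By Lusin's theorem, $\sigma$ agrees with a bounded continuous $\tilde\sigma$ outside a subset of the box of measure $\eta$. For large $n$, we also have $|\sigma_n-\sigma|\le\eta$ outside a subset of measure $\eta$. By Lemma 7, these exceptional sets contribute uniformly little as $\eta\to0$. By (3), so do large values of $|r|$. Since $\tilde\sigma(t,x,u^n)\to\tilde\sigma(t,x,u)$, it follows that
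$$\sigma_n(t,x,u^n)\to\sigma(t,x,u)\quad\text{locally in }dt\,dx\,d\mathbb P\text{-measure}.$$

For each smooth compactly supported test function $\varphi$, the process
$$\langle u_t,\varphi\rangle-\tfrac12\int_s^t\langle u_r,\varphi''\rangle\,dr$$
is therefore a martingale with quadratic variation $\int_s^t\int\sigma(r,x,u)^2\varphi^2\,dx\,dr$. Integrating $1/\sigma(r,x,u)$ against the associated martingale measure gives a white noise for which $u$ solves (1). The distributional and mild formulations are equivalent [S]. ∎

## 5. Uniqueness in law

Fix an initial state $\phi$, a time $T$ and points $x_1,\dots,x_k$. Abbreviate $F(u(T,x_1),\dots,u(T,x_k))$ to $F(u_T)$. Write $v^\varsigma$ for the solution with the smooth coefficient $\varsigma$.

**Lemma 8.** *For Lipschitz $F$,*
$$\mathbb EF\big(v_T^{c\varsigma(\cdot+\delta)}\big)-\mathbb EF(v_T^\varsigma)\to0\qquad\text{as }c\downarrow1,\ \delta\to0,$$
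*uniformly over $\varsigma\in C_b^\infty$ with $0\le\varsigma\le\Lambda$.*

*Proof.* The field $v^{c\varsigma(\cdot+\delta)}+\delta$ solves the equation with coefficient $c\varsigma$ from $\phi+\delta$. By Lemma 4(a), we may therefore take $\delta=0$.

*The line.* The field $v^\varsigma(c^4t,c^2x)$ solves the equation with coefficient $c\varsigma$, a rescaled white noise, and initial state $\phi(c^2\cdot)$. Construct $v^{c\varsigma}$ with this rescaled noise. By Lemma 4(a) and (3),

$$\mathbb E|v^{c\varsigma}-v^\varsigma|(t,x)\le G_t|\phi(c^2\cdot)-\phi|(x)+\mathbb E|v^\varsigma(c^4t,c^2x)-v^\varsigma(t,x)|\to0. \tag{14}$$

The convergence is uniform in $\varsigma$, in bounded $x$, and in $\phi$ from a compact subset of $\mathcal E$.

*The circle.* Rescaling changes the length of the circle, so we compare with the line over short times. Let $P_t$ and $P'_t$ be the semigroups for $\varsigma$ and $c\varsigma$, with $c\le2$. For $\tau\le1$ and an initial state $\psi$, let $Z,Z'$ be the two solutions at time $\tau$ minus their common mean $G_\tau\psi$. Put
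$$\Delta(\psi)=\sup_{x,y}\big|\mathbb EZ'(x)Z'(y)-\mathbb EZ(x)Z(y)\big|\le C.$$

After a rotation, any two points lie in $[-\frac14,\frac14]$. Apply Lemma 4(b) with $R=\frac13$, and interpolate with the fourth moments from (3). At these points, each solution on the circle is within $Ce^{-1/(C\tau)}$ in $L^2(\Omega)$ of the corresponding solution on the line. By (14), for every compact $\mathcal K\subset C(\mathbb T)$,

$$\limsup_{c\downarrow1}\ \sup_\varsigma\ \sup_{\psi\in\mathcal K}\Delta(\psi)\le C\tau^8, \tag{15}$$

where $C$ does not depend on $\mathcal K$.

Let $\Psi$ be $1$-Lipschitz on $L^1(\mathbb T)$. Put $Y_i=Z(i/n)$ and $Y_i'=Z'(i/n)$. The function
$$z\mapsto\Psi\Big(G_\tau\psi+\sum_iz_i1_{J_i}\Big)$$
is $1/n$-Lipschitz in each coordinate. Convolve it with a Gaussian of variance $1/n$ in each coordinate, and call the result $h$. This changes it by at most $n^{-1/2}$, and $|\partial_i\partial_jh|\le n^{-1/2}$. Therefore
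$$\tfrac12n^{-1/2}\Big(\sum_iz_i\Big)^2\pm h\in\mathcal C.$$

Lemma 4(c) gives $Z\preceq Z'$, so $|\mathbb Eh(Y')-\mathbb Eh(Y)|\le n^{3/2}\Delta(\psi)$. By (3), replacing $Z$ and $Z'$ by step functions costs at most $Cn^{-1/2}$. Taking $n=\lceil\tau^{-4}\rceil$, we obtain

$$|P'_\tau\Psi(\psi)-P_\tau\Psi(\psi)|\le C\big(\tau^2+\tau^{-6}\Delta(\psi)\big). \tag{16}$$

Take $\tau=T/m$ and write
$$P'_T-P_T=\sum_{j<m}P'_{j\tau}(P'_\tau-P_\tau)P_{(m-1-j)\tau}.$$
By Lemma 4(a), $P_t$ preserves the class of $1$-Lipschitz functions for the $L^1$ norm. By (3), the laws $P'_{j\tau}(\phi,\cdot)$ are tight, uniformly in $c$ and $\varsigma$. Thus (15) and (16) give
$$\limsup_{c\downarrow1}\ \sup_{\varsigma,\Psi}|P'_T\Psi(\phi)-P_T\Psi(\phi)|\le CT\tau.$$
Let $m\to\infty$. Finally, by (3), the point values in $F$ can be replaced by local averages with a uniformly small error. This makes $F$ Lipschitz on $L^1$, and the lemma follows. ∎

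**Proof of Theorem 2.** Existence follows from Theorem 1. Replacing $u$ by $-u$ if necessary, assume that $\sigma$ is continuous or nondecreasing.

*Smooth coefficients below and above $\sigma$.* Fix $N$ and $c>1$. For all small $\delta>0$,
$$\sigma(r)\le c\,\sigma(r')\quad\text{whenever }|r|\le N+3,\ \ r\le r'\le r+\delta.$$
Convolve $\sigma/c$ with a smooth probability density supported in $(0,\delta)$. Multiply by a smooth cutoff equal to one on $[-N-1,N+1]$ and supported in $[-N-2,N+2]$. The result $\varsigma$ satisfies
$$0\le\varsigma\le\sigma\ \text{ on }\mathbb R,\qquad\sigma\le\varsigma^+:=c^2\varsigma(\cdot+\delta)\ \text{ on }[-N,N].$$

*Lower bound.* Let $u$ be any weak solution from $\phi$. It also solves the equation with the regular coefficient $\max\{\sigma(u(t,x)),\varsigma(r)\}$. Lemma 4(c) gives $v_T^\varsigma\preceq u_T$.

*Upper bound.* On the same probability space, let $\hat u$ solve the equation with coefficient
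$$g(t,x,r)=\min\{\sigma(u(t,x)),\varsigma^+(r)\}.$$
Lemma 4(c) gives $\hat u_T\preceq v_T^{\varsigma^+}$.

The field $u$ itself solves the equation with the regular coefficient
$$g(t,x,r)+\sigma(u(t,x))-g(t,x,u(t,x)).$$
This agrees with $g$ on $[-R,R]$ up to the time $\zeta_N=\inf\{t:\sup_{|x|\le R}|u(t,x)|\ge N\}$. On the line, Lemma 4(b) and (3) give
$$\mathbb E|u-\hat u|(T,x_i)\le Ce^{-(R-|x_i|)^2/(2T)}+C\,\mathbb P(\zeta_N<T)^{1/2}.$$
On the circle, with $R=1$, we have $u=\hat u$ up to $\zeta_N$, so only the second term is needed. Choosing $R$ and then $N$ large makes this error arbitrarily small, uniformly in $c$ and $\delta$.

*Conclusion.* Let $u^1,u^2$ be two weak solutions from $\phi$. Let $F\in\mathcal C$ be Lipschitz, and let $\varepsilon>0$. Choose $R$ and $N$ as above for $u^1$, and then choose $c$ and $\delta$ by Lemma 8. We obtain
$$\mathbb EF(u_T^1)\le\mathbb EF(v_T^{\varsigma^+})+\varepsilon\le\mathbb EF(v_T^\varsigma)+2\varepsilon\le\mathbb EF(u_T^2)+2\varepsilon.$$
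By symmetry, $\mathbb EF(u_T^1)=\mathbb EF(u_T^2)$.

Every function in $C_c^\infty(\mathbb R^k)$ is a difference of two Lipschitz members of $\mathcal C$: add and subtract a large multiple of $(1+(\sum_i z_i)^2)^{1/2}$. Hence $u_T^1$ and $u_T^2$ have the same law, for every $\phi$ and $T$. For a martingale problem, uniqueness of the one-time marginals from every initial state implies uniqueness in law, by conditioning [SV, §6.2]. ∎

## References

[BD] M. Boué, P. Dupuis, A variational representation for certain functionals of Brownian motion, *Ann. Probab.* 26 (1998).

[CFG] J. T. Cox, K. Fleischmann, A. Greven, Comparison of interacting diffusions and an application to their ergodic theory, *Probab. Theory Related Fields* 105 (1996).

[FKP] R. Fefferman, C. Kenig, J. Pipher, The theory of weights and the Dirichlet problem for elliptic equations, *Ann. of Math.* 134 (1991).

[H1] Y. Han, Exponential ergodicity of stochastic heat equations with Hölder coefficients, arXiv:2211.08242.

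[H2] Y. Han, Stochastic heat equation with nondegenerate Hölder diffusion coefficient: uniqueness below the three-fourth threshold, arXiv:2608.01279.

[H3] Y. Han, Weak uniqueness for the stochastic heat equation with nondegenerate diffusion: the full Hölder regime, arXiv:2611.07310.

[JKM] M. Joseph, D. Khoshnevisan, C. Mueller, Strong invariance and noise-comparison principles for some parabolic stochastic PDEs, *Ann. Probab.* 45 (2017).

[K] N. V. Krylov, *Controlled Diffusion Processes*, Springer, 1980.

[KS] N. V. Krylov, M. V. Safonov, A certain property of solutions of parabolic equations with measurable coefficients, *Math. USSR-Izv.* 16 (1981).

[L] J. Lehec, Representation formula for the entropy and functional inequalities, *Ann. Inst. H. Poincaré Probab. Statist.* 49 (2013).

[LS] P.-S. Li, Z. Sun, Pathwise nonuniqueness among nonnegative solutions to the density SPDE of super-Brownian motion, arXiv:2612.17220.

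[LXY1] P.-S. Li, J. Xiong, X. Yang, Pathwise uniqueness for the stochastic heat equation with a 3/4-Hölder diffusion coefficient, arXiv:2611.26544.

[LXY2] P.-S. Li, J. Xiong, X. Yang, Well-posedness and particle approximation for a stochastic heat equation with density-dependent branching noise, arXiv:2612.06210.

[MMP] C. Mueller, L. Mytnik, E. Perkins, Nonuniqueness for a parabolic SPDE with 3/4−ε-Hölder diffusion coefficients, *Ann. Probab.* 42 (2014).

[MP] L. Mytnik, E. Perkins, Pathwise uniqueness for stochastic heat equations with Hölder continuous coefficients: the white noise case, *Probab. Theory Related Fields* 149 (2011).

[PZ] S. Peszat, J. Zabczyk, Strong Feller property and irreducibility for diffusions on Hilbert spaces, *Ann. Probab.* 23 (1995).

[S] T. Shiga, Two contrasting properties of solutions for one-dimensional stochastic partial differential equations, *Canad. J. Math.* 46 (1994).

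[SV] D. W. Stroock, S. R. S. Varadhan, *Multidimensional Diffusion Processes*, Springer, 1979.

[W] F.-Y. Wang, Harnack inequality for SDE with multiplicative noise and extension to Neumann semigroup on nonconvex manifolds, *Ann. Probab.* 39 (2011), 1449–1467.

[Wa] J. B. Walsh, *An Introduction to Stochastic Partial Differential Equations*, Lecture Notes in Math. 1180, Springer, 1986.

[WZ] F.-Y. Wang, T. Zhang, Log-Harnack inequality for mild solutions of SPDEs with strongly multiplicative noise, arXiv:1210.6416.

[X] B. Xie, Log-Harnack inequality for reflected SPDEs driven by multiplicative noises and its applications, arXiv:1805.01169.

[Z] S.-Q. Zhang, Harnack inequality for semilinear SPDE with multiplicative noise, arXiv:1208.2343.
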